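\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\def\CM{\mathbb{C}}\def\DM{\mathbb{D}}\def\FM{\mathbb{F}}\def\KM{\mathbb{K}}
\def\OM{\mathbb{O}}\def\QM{\mathbb{Q}}\def\VM{\mathbb{V}}\def\ZM{\mathbb{Z}}
\def\CC{\mathcal{C}}\def\EC{\mathcal{E}}\def\FC{\mathcal{F}}\def\GC{\mathcal{G}}
\def\KC{\mathcal{K}}\def\LC{\mathcal{L}}\def\MC{\mathcal{M}}\def\NC{\mathcal{N}}
\def\OC{\mathcal{O}}\def\PC{\mathcal{P}}\def\SC{\mathcal{S}}
\def\fg{\mathfrak{g}}\def\fl{\mathfrak{l}}\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}\def\fu{\mathfrak{u}}\def\fz{\mathfrak{z}}
\def\GB{\mathbf{G}}\def\ic{\mathbf{IC}}\def\pt{\mathrm{pt}}
\def\I{\mathrm{I}}\def\R{\mathrm{R}}\def\ov{\overline}\def\wt{\widetilde}
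\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Parity sheaves on nilpotent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Overview}

Let $G$ be a connected complex reductive group with Lie algebra $\fg$, Weyl group $W$ and nilpotent cone $\NC$. Juteau, Mautner and Williamson \cite[\S 4.3]{JMW} showed that an equivariant local system on a nilpotent orbit has at most one indecomposable parity extension, provided that the residue characteristic $p$ of the coefficients is pretty good for $G$. They constructed all these extensions for $GL_n$. For other groups they left open the question of the primes for which parity sheaves exist, are perverse, or are intersection cohomology complexes. We answer all three parts, in the whole range in which they define parity sheaves.

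\begin{thm}\label{main}
Let $k$ be a complete local principal ideal domain whose residue characteristic $p>0$ is pretty good for $G$.
\begin{enumerate}
\item The parity sheaf $\EC(\OC,\LC)$ exists for every nilpotent orbit $\OC$ and every indecomposable $G$-equivariant local system $\LC$ of free $k$-modules on $\OC$.
\item Every $\EC(\OC,\LC)$ is perverse.
\item Parabolic induction and restriction preserve parity complexes.
\item If $k$ is a field, then all the $\EC(\OC,\LC)$ are intersection cohomology complexes if and only if $p\nmid|W|$.
\end{enumerate}
\end{thm}

We also identify these sheaves. In each series of the generalised Springer correspondence they are in bijection with the Young modules of the relative Weyl group, whose characters determine their stalks (Theorem~\ref{young}). One step of the proof is of independent interest.

\begin{thm}\label{introclean}
Mautner's cleanness conjecture holds: in rather good characteristic, the modular reduction of a characteristic zero cuspidal local system on a nilpotent orbit is clean.
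\end{thm}

At the remaining primes the uniqueness theorem of \cite{JMW} no longer applies, but one can still ask for even extensions. We settle this for constant local systems; other local systems are not treated at such primes.

\begin{thm}\label{anyp}
\begin{enumerate}
\item The integral cohomology of each fibre of the Jacobson--Morozov resolution of a nilpotent orbit closure is free and concentrated in even degrees. Hence the constant sheaf on any nilpotent orbit has an even extension, for any coefficients.
\item Let $k$ be a field of characteristic $p>0$. The sheaf $\underline k_\OC[\dim\OC]$ has a perverse even extension to $\ov\OC$ for every nilpotent orbit $\OC$ if and only if $p$ is good.
\end{enumerate}
\end{thm}

Part (1) answers \cite[Question 4.19]{JMW}, with evenness of a resolution understood as the condition on its fibres which makes the direct image of the constant sheaf even.

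\subsection{Outline}

In Section~\ref{sec-clean} we construct a transfer map for parabolic induction and compute it on intersection cohomology complexes. A count modulo $p$ then gives Theorem~\ref{introclean}. Section~\ref{sec-exist} proves existence. Hyperbolic localisation reduces the evenness of stalks to the case of the open orbit in a graded piece of $\fg$, which we handle by estimating the depth of a module of extensions. In Section~\ref{sec-perv} the transfer map is used again, to prove perversity, and the Young modules appear. Section~\ref{sec-any} contains the proof of Theorem~\ref{anyp}.

\subsection{Related work}

\subsubsection{Existence}
For constant local systems, existence follows from the affine pavings of Fresse \cite{Fr} in classical types and of Xue \cite{Xu} in types $G_2$, $F_4$ and $E_6$. These pavings also give Theorem~\ref{anyp}(1) outside types $E_7$ and $E_8$. Our proof of that statement is a reduction to the theorem of De Concini, Lusztig and Procesi \cite{DLP}. The link between parity sheaves for $GL_n$ and Schur algebras is due to Mautner and Achar--Mautner \cite{Ma,AM}.

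\subsubsection{Cleanness}
In characteristic zero cleanness is due to Lusztig \cite{Lu2}; see \cite{RR} for its deduction from orthogonality. Mautner's conjecture is stated in \cite[Conjecture 1.2]{AHJR3}. It is proved there when $p\nmid|W|$, and in type $A$, the exceptional types and types $B_4$, $C_3$, $D_5$. Achar and Chatterjee \cite{AC} have proposed an approach to the other classical groups. Theorem~\ref{introclean} makes the block decomposition of \cite[Theorem 1.6]{AHJR3} unconditional. Our transfer argument imitates Higman's criterion for finite groups, and uses the description of restriction on the regular locus found in \cite{Mi,Gu}.

\subsubsection{Graded Lie algebras}
The passage to graded Lie algebras, and the Mackey formula for them, come from \cite{DLP} and \cite{Lu3}. Chatterjee \cite{Ch} constructed parity sheaves on graded Lie algebras assuming two conjectures: cleanness, and the parity of complexes induced from cuspidal pairs. Both are proved here. Relations between evenness and homological properties of extension algebras were studied by Kato \cite{Ka} and McNamara \cite{Mc}.

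\section{Induction and cleanness}\label{sec-clean}

\subsection{Notation and assumptions}\label{notation}

We use the terminology of \cite[\S 2]{JMW}, with the constant pariversity. Thus a complex is $*$-even if its stalks are free and vanish in odd degrees, and even if it is both $*$-even and $!$-even. Nilpotent orbits have even dimension. We write $\FC\approx\GC$ when $\FC$ and $\GC$ are isomorphic up to an even shift.

A prime $p$ is \emph{rather good} if it is good and does not divide $|Z(G)/Z(G)^\circ|$. Equivalently, it divides the order of no $A_G(x)=G_x/G_x^\circ$ with $x\in\NC$ \cite[Lemma 2.1]{AHJR3}. It is \emph{pretty good} if, in addition, it is not a torsion prime for the reductive quotient of any $G_x^\circ$ \cite[Remark 4.18]{JMW}. Both properties pass to Levi subgroups. In this section $p$ is rather good, and in Sections~\ref{sec-exist} and~\ref{sec-perv} it is pretty good.

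Let $\KM$ be a finite extension of $\QM_p$ which splits all subgroups of the $A_G(x)$ and all subquotients of $W$. Let $\OM$ be its ring of integers, $\varpi$ a uniformiser and $\FM$ the residue field. Coefficients are in $\OM$ unless we say otherwise, and $\KM\FC$, $\FM\FC$ denote derived extensions of scalars. A \emph{pair} $(\OC,\LC)$ consists of a nilpotent orbit and an indecomposable equivariant local system of free $\OM$-modules on it. Extension of scalars identifies such $\LC$ with the irreducible equivariant local systems over $\KM$, and also over $\FM$. The complex $\ic(\OC,\LC)$ has endomorphism ring $\OM$. It is torsion free, meaning that $\varpi$ acts injectively on it as a perverse sheaf. The complexes $\ic(\OC,\LC)$ with $\OC$ in a closed set generate the triangulated category of complexes supported on that set.

Let $P$ be a parabolic subgroup with Levi factor $L$, and write $\fp=\fl\oplus\fu$. Let $\pi:\wt\fg=G\times^P\fp\to\fg$ be the action map. Let $q^\dagger:D_L(\fl)\to D_P(\fp)\simeq D_G(\wt\fg)$ be pull-back, shifted by $2\dim\fu$. Parabolic induction is $\Ind=\Ind_L^G=\pi_*q^\dagger$. We write $\Res=\Res_L$ for its left adjoint and $\Res'$ for its right adjoint. These functors preserve nilpotent support, and are $t$-exact on complexes with nilpotent support \cite[\S 4]{AHR}. The Fourier--Sato transform $\FC\mapsto\widehat\FC$ is a $t$-exact equivalence on conic equivariant complexes. It commutes with $\Ind$, and so with both adjoints \cite[\S 4]{Mi}, \cite[\S 2]{AHJR1}.

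We call a pair, or its complex $\CC=\ic(\OC,\LC)$, \emph{cuspidal} if $\KM\CC$ is cuspidal. We use the following results of Lusztig \cite{Lu1}, \cite[Theorem 24.8]{Lu2}.
\begin{itemize}
\item[(L1)] For each pair there are a Levi subgroup $M$ and a cuspidal $\CC$ for $M$, unique up to conjugacy, such that $\KM\ic(\OC,\LC)$ is a summand of $\KM\Ind_M^G\CC$. We say that the pair lies in the \emph{series} of $(M,\CC)$. The group $M$ has minimal dimension among the Levi subgroups to which $\KM\ic(\OC,\LC)$ has non-zero restriction.
\item[(L2)] A cuspidal pair is supported on a distinguished orbit and is determined by its central character.
\item[(L3)] For $SL_n$, an orbit carries an irreducible local system with a given central character of order $d$ if and only if $d$ divides all its Jordan block sizes. This local system is unique. The corresponding $M$ has all blocks of size $d$, and the cuspidal orbit is regular in $\fm$.
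\item[(L4)] The complexes $\KM\ic(\OC,\LC)$ are even.
\end{itemize}
Finally, we write $\fg=\fz(\fg)\oplus\fg'\oplus\fg''$, where $\fg'$ is the sum of the simple ideals of type $A$ and $\fg''$ is the sum of the others.

\subsection{A transfer map}

\begin{prop}\label{transfer}
For each parabolic subgroup $P$ there is an endomorphism $\theta_P$ of the identity functor of $D_G(\NC)$ with the following properties.
\begin{enumerate}
\item On any $\FC$ it factors through $\Ind\Res\FC$.
\item If $(\OC,\LC)$ lies in the series of $(M,\CC)$, then $\theta_P$ acts on $\ic(\OC,\LC)$ as multiplication by the number $|(G/P)^M|$ of fixed points of $M$ on $G/P$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fl^\circ$ be the set of $x\in\fl$ such that $\ad x$ is invertible on $\fg/\fl$. The part of $\wt\fg$ lying over $\fl^\circ$ is $\wt\fg^\circ\cong G\times^L\fl^\circ$. On it $\pi$ is \'etale and $q^\dagger$ is an equivalence. For $\GC\in D_G(\fg)$ the adjunction maps
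\[
a:\pi^*\GC\to q^\dagger\Res\GC,\qquad b:q^\dagger\Res'\GC\to\pi^!\GC
\]
are therefore isomorphisms on $\wt\fg^\circ$. So there is a unique natural isomorphism $c:\Res\GC|_{\fl^\circ}\to\Res'\GC|_{\fl^\circ}$ such that $b\circ q^\dagger c\circ a$ is the canonical identification of $\pi^*\GC$ with $\pi^!\GC$ on $\wt\fg^\circ$.

Take $\GC=\widehat\FC$ with $\FC\in D_G(\NC)$. Then $\Res\GC$ and $\Res'\GC$ are Fourier transforms of complexes supported in $[\fl,\fl]$. Hence they lie in the image of the fully faithful functor $r^*$, where $r:\fl\to[\fl,\fl]$ is the projection along $\fz(\fl)$. Choose $z\in\fz(\fl)$ with non-zero integer eigenvalues on $\fg/\fl$, and let $\|x\|$ be the spectral radius of $\ad x$ on $\fg$. Then $\sigma(x)=x+(1+\|x\|)z$ is a continuous $L$-equivariant section of $r$ with values in $\fl^\circ$. We obtain a natural isomorphism
\[
\tilde c=r^*\sigma^*c:\Res\GC\to\Res'\GC.
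\]
Define $\theta_P$ to be the inverse Fourier transform of the composition
\[
\GC\to\Ind\Res\GC\xrightarrow{\ \Ind\tilde c\ }\Ind\Res'\GC\to\GC .
\]
This gives (1). The map $r|_{\fl^\circ}$ is smooth and surjective with connected fibres, so pull-back along it is fully faithful on perverse sheaves \cite[4.2.5]{BBD}. Thus, if $\FC$ is perverse, $c$ is pulled back from $[\fl,\fl]$, and $\tilde c$ extends $c$.

Now let $\FC=\ic(\OC,\LC)$. Then $\theta_P$ is a scalar, and we may compute it on any non-zero stalk of $\KM\GC$. For the rest of the proof we extend scalars to $\KM$. Since $a$ is invertible on $\wt\fg^\circ$, we have $(\Res_L\GC)_x\approx\GC_x$ for $x\in\fl^\circ$. In particular $\GC_x\ne0$ implies $\Res_{Z_G(x_s)}\GC\neq0$, where $x_s$ is the semi-simple part. Applying this remark to the group $L$, and using transitivity and (L1), we find
\begin{equation}\label{support}
(\Res_L\GC)_x\neq0\ \Longrightarrow\ \dim Z_L(x_s)\geq\dim M
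\end{equation}
for every Levi subgroup $L$, including $G$. As $\Res_M\GC$ is non-zero and constant along $\fz(\fm)$, there is $y\in\fm^\circ$ with $\GC_y\ne0$. We have $Z_G(y_s)\subset M$, and \eqref{support} forces equality.

On the stalk at $y$, our endomorphism factors through $H^\bullet(\pi^{-1}(y),q^\dagger\Res\GC)$. The image $x\in\fl$ of a point of $\pi^{-1}(y)$ has $x_s$ conjugate to $y_s$. If $(\Res\GC)_x\neq0$, then \eqref{support} gives $Z_L(x_s)=Z_G(x_s)$, that is, $x\in\fl^\circ$. So only the points of $\pi^{-1}(y)\cap\wt\fg^\circ$ contribute. They are isolated in the fibre, $\pi$ is a local homeomorphism at each, and each contributes the identity by the definition of $c$. These points are the conjugates $\fp_1$ of $\fp$ which contain $y$ and for which $\ad y$ is invertible on $\fg/\fp_1$. As $\fm$ is the generalised kernel of $\ad y$, they are the conjugates of $\fp$ containing $\fm$.
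\end{proof}

\begin{lem}\label{marks}
Let $M$ be a Levi subgroup with $\fm\not\supset\fg''$. Then $p\nmid|(G/P)^M|$ for some proper parabolic subgroup $P$.
\end{lem}

\begin{proof}
Choose a maximal torus $T\subset M$, and write $W(L)$ for the Weyl group of a Levi subgroup $L\supset T$. If $L$ is a Levi factor of $P$, then $|(G/P)^M|$ is the number of fixed points of $W(M)$ on $W/W(L)$. So we may assume that $G$ is simple, simply connected and not of type $A$, and that $M\ne G$. In particular $p\nmid|Z(G)|$.

Let $t\in T$ have order $p$. Its centraliser is connected and proper, with root system $\Phi_t\subset\Phi$, say. As $p$ is good, $\ZM\Phi/\ZM\Phi_t$ has no $p$-torsion. A root $\alpha\in\QM\Phi_t$ therefore satisfies $\alpha(t)^n=1$ for some $n$ prime to $p$, and so lies in $\Phi_t$. Hence $Z_G(t)$ is a Levi subgroup. It follows that the $W$-set $T[p]\setminus\{1\}$ is a disjoint union of sets $W/W(L_i)$ with $L_i\neq G$. The fixed points of $W(M)$ on $T[p]$ form a $p$-group, which is non-trivial since it contains $Z(M)^\circ[p]$. Thus $\sum_i|(G/P_i)^M|\equiv-1 \pmod p$.
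\end{proof}

\subsection{Cleanness}

The following contains Theorem~\ref{introclean}, by reduction modulo $\varpi$.

\begin{thm}\label{clean}
Let $\CC=\ic(\OC_0,\LC_0)$ be cuspidal. If $\FC=\ic(\OC,\LC)$ for any other pair, then $\Hom^\bullet(\CC,\FC)=\Hom^\bullet(\FC,\CC)=0$. The restriction and corestriction of $\CC$ to $\ov{\OC_0}\setminus\OC_0$ vanish.
\end{thm}

\begin{proof}
For a proper parabolic subgroup, $\Res\CC$ and $\Res'\CC$ are torsion free by $t$-exactness, and vanish over $\KM$. So they vanish, and $\CC$ is orthogonal on both sides to every properly induced complex.

Let $\FC$ lie in a series with Levi subgroup $M$. If $\fm\not\supset\fg''$, then Proposition~\ref{transfer} and Lemma~\ref{marks} show that $\FC$ is a summand of a properly induced complex, and we are done. We are also done if $\FC$ and $\CC$ have different central characters. Indeed, $Z(G)$ acts on the identity functor, and distinct roots of unity of order prime to $p$ differ by a unit.

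Suppose that neither applies. Pull both pairs back to the simply connected cover of the derived group, where they become external products. Their factors on $\fg''$ are cuspidal with the same central character, so they agree by (L2). On a factor $SL_n$ the central character of $\CC$ has order $n$, and by (L3) only one pair has this character. Hence $\FC=\CC$, which was excluded.

In particular, $\CC$ is orthogonal on both sides to all complexes supported on $\ov{\OC_0}\setminus\OC_0$. The last statement follows by adjunction.
\end{proof}

\section{Existence}\label{sec-exist}

In this section we prove parts (1) and (3) of Theorem~\ref{main} over $\OM$. The induction requires us to consider, along with $\NC$, its fixed points under tori.

\subsection{Fixed points of tori}\label{tori}

Let $\GB=G\times\CM^\times$ act on $V=\fg$ by $(g,t)v=t^{-2}\Ad(g)v$. Its orbits on $\NC$ are those of $G$. For $x\in\NC$, an $\mathfrak{sl}_2$-triple through $x$ gives a cocharacter $h$ of $G$. We call $\gamma(t)=(h(t),t)$ a \emph{Jacobson--Morozov cocharacter} of $x$. It fixes $x$ and has only negative weights on $V/[\fg,x]$. The group $\GB_x$ has Levi factor $Z_{G_x}(h)\times\gamma(\CM^\times)$. Hence $\pi_0(\GB_x)=A_G(x)$, and every maximal torus of $\GB_x$ contains such a $\gamma$. Let $r(x)$ be the rank of $\GB_x$.

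For a torus $S\subset\GB$, let $\GB^S$ be its centraliser and put $D(S)=D_{\GB^S}(\NC^S)$. We regard its objects as complexes on $V^S$. This category depends only on $\GB^S$ and $V^S$. If $S\subset G$, then $\NC^S$ is the nilpotent cone of $Z_G(S)$; otherwise $\NC^S=V^S$. If $(S\cap G)^\circ$ is not central in $G$, then $D(S)$ is one of the categories attached to a proper Levi subgroup.

The $\GB^S$-orbits on $\NC^S$ are the components of the smooth varieties $\OC^S$, so they are finite in number. The normal space to the orbit of $x$ in $V^S$ is $(V/[\fg,x])^S$. The stabiliser of $x$ is $\GB_x^S=Z_{\GB_x}(S)$. Its component group embeds in $A_G(x)$, and the reductive quotient of its identity component is a Levi subgroup of that of $\GB_x^\circ$. As in \cite[Lemma 4.17]{JMW}, the parity conditions therefore hold for $D(S)$. Moreover, $H^\bullet_{(\GB_x^S)^\circ}(\pt,\FM)$ is a polynomial ring on $r(x)$ generators of even degree.

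We have $r(x)\ge\dim S$ for $x\in\NC^S$. If equality holds, then $S$ contains a Jacobson--Morozov cocharacter of $x$. In that case $\NC^S=V^S$ and the orbit of $x$ is open, so there is at most one such orbit.

\subsection{Hyperbolic induction and restriction}

This subsection is valid for coefficients in $\ZM$, $\OM$ or $\FM$. Let $\lambda$ be a cocharacter of $\GB^S$, and let $S\lambda$ be the torus generated by $S$ and its image. Put $E=V^S$, and let $E^{\lambda\ge0}$, $E^{\lambda>0}$, $E^\lambda$ be the evident sums of weight spaces. Let $P_\lambda\subset\GB^S$ be the parabolic subgroup defined by $\lambda$, with unipotent radical $U_\lambda$. Consider
\[
E^\lambda\xleftarrow{\ q\ }E^{\lambda\geq0},\qquad \pi:\GB^S\times^{P_\lambda}E^{\lambda\ge0}\to E .
\]
Define $\R_\lambda:D(S)\to D(S\lambda)$ by $\R_\lambda\FC=q_!(\FC|_{E^{\lambda\ge0}})$. Call $\lambda$ \emph{admissible} if $S\not\subset G$, or if the $\CM^\times$-component of $\lambda$ is non-negative. For admissible $\lambda$ the functor
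\[
\I_\lambda=\pi_*q^*[2\dim E^{\lambda>0}]
\]
preserves nilpotent support, and is right adjoint to $\R_\lambda$. We use $\I_\lambda$ only in this case. When $S$ is trivial and $\lambda$ lies in $G$, we recover $\Ind$ and $\Res$.

Both functors commute with extension of scalars. If $\mu$ commutes with $\lambda$ and $n\gg0$, base change gives
\begin{equation}\label{trans}
\R_\mu\R_\lambda\cong\R_{n\lambda+\mu},\qquad \I_\lambda\I_\mu\cong\I_{n\lambda+\mu}.
\end{equation}
Braden's theorem \cite{Br} gives $\DM\R_\lambda\cong\R_{-\lambda}\DM$.

\begin{lem}\label{local}
Let $x\in\NC^S$.
\begin{enumerate}
\item Let $\mu$ be a cocharacter of $\GB^S_x$ with only negative weights on the normal space to the orbit of $x$. For $\FC\in D(S)$ we have $(\R_\mu\FC)_x\approx\FC_x$, compatibly with the action of $\pi_0(\GB_x^{S\mu})$. Also $(\R_{-\mu}\FC)_x\approx i_x^!\FC$.
\item Let $\gamma$ be a Jacobson--Morozov cocharacter of $x$ commuting with $S$, and let $\FC\in D(S\gamma)$. Then $\I_\gamma\FC$ is supported on the closure of the orbit of $x$. We have $(\I_\gamma\FC)_x\approx\FC_x$, compatibly with the action of $\pi_0(\GB_x^{S\gamma})=\pi_0(\GB_x^S)$.
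\end{enumerate}
\end{lem}

\begin{proof}
(1) The orbit $U_\mu x$ is open in $x+E^{\mu>0}$ by the hypothesis on weights. It is closed because $U_\mu$ is unipotent. So $\FC$ is constant on this affine space, which gives the first claim. The $\GB^{S\mu}$-orbit of $x$ is open in $E^\mu$, so stalks and costalks at $x$ agree up to an even shift in $D(S\mu)$. The second claim now follows from the first by Braden's theorem.

(2) The orbit $P_\gamma x$ is dense in $E^{\gamma\ge0}$. The source of $\pi$ is a subvariety of the Jacobson--Morozov resolution of $\ov{Gx}$, so $\pi^{-1}(x)$ is a single point.
\end{proof}

In any maximal torus of $\GB_x^S$, the cocharacters $\mu$ as in (1) are the lattice points of an open cone. This cone is non-empty, as it contains some $\gamma$.

\begin{lem}[Mackey formula]\label{mackey}
Let $\lambda$, $\mu$ be cocharacters of a maximal torus of $\GB^S$ and let $\FC\in D(S\lambda)$. Then $\R_\mu\I_\lambda\FC$ is an iterated extension of even shifts of complexes $\I_{w\lambda}\R_\mu({}^w\FC)$, with $w$ in the Weyl group of $\GB^S$.
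\end{lem}

\begin{proof}
By base change, $\R_\mu\I_\lambda\FC$ is a direct image with compact supports from $\pi^{-1}(E^{\mu\geq0})$. Filter this variety by the $P_\mu$-orbits on $\GB^S/P_\lambda$. On replacing $(\lambda,\FC)$ by $(w\lambda,{}^w\FC)$, it suffices to treat the orbit of the base point. Put $E'=E^{\mu\ge0}\cap E^{\lambda\ge0}$ and $E''=E^\mu\cap E^{\lambda\ge0}$. The map from this piece to $E^\mu$ factors as
\[
P_\mu\times^{P_\mu\cap P_\lambda}E'\longrightarrow\GB^{S\mu}\times^{Q}E''\longrightarrow E^\mu,
\qquad Q=\GB^{S\mu}\cap P_\lambda .
\]
The second arrow is the one defining $\I_\lambda$ on $E^\mu$. The direct image under the first is determined by its $Q$-equivariant restriction to $E''$. The inverse image of $E''$ is $U_\mu\times^{U_\mu\cap P_\lambda}E'$. Up to an even shift, we may replace it by the affine space bundle $U_\mu\times E'$ over it. The latter is in turn an affine space bundle over
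\[
E''\times_{E^\lambda\cap E^\mu}(E^\lambda\cap E^{\mu\geq0}),
\]
and our complex is the pull-back of $\FC$ from the second factor. All these maps are $Q$-equivariant. By base change, the direct image to $E''$ is an even shift of the pull-back of $\R_\mu\FC$.
\end{proof}

\subsection{Strongly even complexes}

\begin{defi}
A complex $\FC\in D(S)$ is \emph{strongly even} if $\R_\mu\FC$ is $*$-even for every cocharacter $\mu$ of $\GB^S$.
\end{defi}

Strongly even complexes are even, by Lemma~\ref{local}(1). They are stable under extensions, summands and even shifts, and under all $\R_\mu$ by \eqref{trans}. A complex over $\OM$ is strongly even if and only if its modular reduction is \cite[\S 2.5]{JMW}. Since $\pi_0(\GB_x)=A_G(x)$, we may regard each $\ic(\OC,\LC)$ as $\GB$-equivariant.

\begin{thm}\label{strong}
Let $S\subset\GB$ be a torus.
\begin{itemize}
\item[(a)] Over $\OM$ or $\FM$, each $\I_\lambda:D(S\lambda)\to D(S)$ preserves strongly even complexes.
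\item[(b)] Cuspidal complexes on $\NC$ are strongly even.
\item[(c)] Every indecomposable equivariant local system of free $\OM$-modules on an orbit in $\NC^S$ has a strongly even extension to the closure of that orbit.
\end{itemize}
\end{thm}

We begin with three lemmas, in which the coefficients are $\FM$. Put $\Lambda=H^\bullet_\GB(\pt,\FM)$. It acts on all the graded spaces $\Hom^\bullet$ below, compatibly with adjunctions. For a closed subgroup $J\subset\GB$, the ring $H_J^\bullet(\pt,\FM)$ is finite over $\Lambda$. Dimension and depth refer to finitely generated graded $\Lambda$-modules, and the zero module has infinite depth. Recall that depth is unchanged by restriction along a finite ring map. Recall also that a non-zero submodule of a module of depth $\ge n$ has dimension $\geq n$.

\begin{lem}\label{depth}
Let $\FC$, $\FC'$ be equivariant complexes on a locally closed union of orbits $Y\subset\NC^S$. Then $\Hom^\bullet(\FC,\FC')$ is finitely generated, of dimension at most $\max_{y\in Y}r(y)$. If $\FC$ is $*$-even and $\FC'$ is $!$-even, it vanishes in odd degrees and has depth at least $\min_{y\in Y}r(y)$.
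\end{lem}

\begin{proof}
Suppose first that $Y$ is the orbit of $y$. Between two local systems, $\Hom^\bullet$ is a summand of a finite free module over $H^\bullet_{(\GB^S_y)^\circ}(\pt,\FM)$, with generators in degree zero. It therefore has dimension $\le r(y)$ and depth $\geq r(y)$. The first claim follows by d\'evissage. For the second, the long exact sequences in the proof of \cite[Proposition 2.6]{JMW} break into short exact sequences of $\Lambda$-modules. They filter $\Hom^\bullet(\FC,\FC')$ by even shifts of such modules.
\end{proof}

\begin{lem}\label{point}
Let $C$ be an algebraic group whose identity component is a central torus $S$, with $A=C/S$ of order prime to $p$. Let $\MC,\MC'\in D_C(\pt)$, and suppose that $\Hom^\bullet(\MC,\MC')$ is free over $H^\bullet_S=H^\bullet_S(\pt,\FM)$. Then, as graded vector spaces,
\[
\Hom_A(H^\bullet\MC,H^\bullet\MC')\cong\FM\otimes_{H^\bullet_S}\Hom^\bullet(\MC,\MC').
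\]
\end{lem}

\begin{proof}
We have $H_C^\bullet(\pt,\FM)=H_S^\bullet$. A homogeneous basis gives a map from a sum of shifts of $\FM$ to $\DM\MC\otimes\MC'$, whose cone $\GC$ has $H_C^\bullet(\GC)=0$. In the spectral sequence $H_S^\bullet\otimes(H^\bullet\GC)^A\Rightarrow H_C^\bullet(\GC)$, a non-zero term of lowest degree would survive. Hence $(H^\bullet\GC)^A=0$.
\end{proof}

\begin{lem}\label{nocusp}
Let $L$ be a Levi subgroup, $\CC$ the reduction of a cuspidal complex for $L$, and $\GC\in D(Z(L)^\circ)$. If $\End^\bullet(\GC)$ has depth greater than $\dim Z(L)+1$, then $\Hom^\bullet(\GC,\CC)=\Hom^\bullet(\CC,\GC)=0$.
\end{lem}

\begin{proof}
The orthogonality in Theorem~\ref{clean} persists after reduction modulo $\varpi$. It also holds $L\times\CM^\times$-equivariantly, by the spectral sequence for $B\CM^\times$. So $\GC=\GC_1\oplus\GC_2$, where $\GC_1$ lies in the triangulated category generated by $\CC$, and $\GC_2$ is orthogonal to $\CC$. By cleanness, $\GC_1$ is extended by zero from the cuspidal orbit. This orbit is distinguished, so its points have $r=\dim Z(L)+1$. By Lemma~\ref{depth}, the submodule $\End^\bullet(\GC_1)$ of $\End^\bullet(\GC)$ has dimension at most $\dim Z(L)+1$. It is therefore zero.
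\end{proof}

We now prove Theorem~\ref{strong}, by induction on the semi-simple rank of $G$. Parts (a) and (b) may be checked over $\FM$. We shall use the following observation several times.

\begin{itemize}
\item[$(*)$] Suppose that $D(S\nu)=D(S')$ and that (a) holds for the torus $S'$. Let $\FC\in D(S\lambda)$ and $\FC'\in D(S')$ be strongly even. Then $\R_\nu\I_\lambda\FC$ is strongly even. If $\nu$ is admissible, then $\Hom^\bullet(\I_\lambda\FC,\I_\nu\FC')$ vanishes in odd degrees and has depth at least $\dim S'$.
\end{itemize}
Indeed, after conjugating we may apply Lemma~\ref{mackey}, which gives the first statement. The second follows by adjunction and Lemma~\ref{depth}.

\begin{proof}[Proof of (a)]
We use descending induction on $\dim S$. If $\lambda$ lies in $S$, then $\I_\lambda$ is the identity; this covers the case of a maximal torus. Let $\mathcal I$ be the class of complexes $\I_\lambda\FC\in D(S)$ with $\lambda$ not in $S$ and $\FC$ strongly even. Fix $\KC=\I_\lambda\FC$ in $\mathcal I$.

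\emph{Step 1: reduction to one orbit.} By $(*)$ and induction, $\R_\mu\KC$ is strongly even whenever $\mu$ does not lie in $S$. It remains to show that $\KC$ is $*$-even. If $r(y)>\dim S$, we can choose $\mu$ outside $S$ to which Lemma~\ref{local}(1) applies at $y$. So the stalk and costalk of $\KC$ at $y$ are even.

We may thus assume that there is $x\in\NC^S$ with $r(x)=\dim S$. Let $j$ be the inclusion of its orbit, which is open, and $i$ the inclusion of the complement. Then $S=S_0\times\gamma(\CM^\times)$, where $S_0$ is a maximal torus of $G_x$. Put $L=Z_G(S_0)$. Then $S_0=Z(L)^\circ$ and $x$ is distinguished in $\fl$. The group $C=\GB^S_x$ is a Levi factor of $(L\times\CM^\times)_x$. Its identity component $S$ is central, and $A=C/S=A_L(x)$.

\emph{Step 2: for $\KC'\in\mathcal I$, the graded space $\Hom_A(H^\bullet\KC_x,H^\bullet\KC'_x)$ vanishes in odd degrees.} Consider the long exact sequence relating
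\[
N_1=\Hom^\bullet(i^*\KC,i^!\KC'),\quad N_2=\Hom^\bullet(\KC,\KC'),\quad N_3=\Hom^\bullet(j^*\KC,j^*\KC').
\]
By Step 1 and Lemma~\ref{depth}, $N_1$ has depth $>\dim S$. By $(*)$, $N_2$ has depth $>\dim S$ and vanishes in odd degrees. The module $N_3$ has dimension $\le\dim S$, so the connecting map $N_3\to N_1$ is zero. We obtain an exact sequence
\[
0\to N_1\to N_2\to N_3\to0 .
\]
Hence $N_3$ vanishes in odd degrees and has depth $\geq\dim S$. By the Auslander--Buchsbaum formula it is free over $H_S^\bullet$, and Lemma~\ref{point} gives the claim.

\emph{Step 3: no irreducible $\FM A$-module $\rho$ occurs in $H^{\mathrm{odd}}\KC_x$.} The module $\rho$ determines a pair for $L$, lying in the series of some $(M,\CC)$.

Suppose first that $M\neq L$. Write $\Ind_M^L=\I_\nu$, where $\nu$ is a non-central cocharacter of $L$, chosen to commute with $\gamma$. By (L1) and universal coefficients, $\rho$ occurs in the stalk of $\I_\nu\FM\CC$ at $x$ in the even degree $-\dim Lx$. By Lemma~\ref{local}(1), it occurs in an even degree in $(\R_\gamma\I_\nu\FM\CC)_x$. Now $\CC$ is strongly even by (b) for $M$, and no conjugate $w\nu$ in $L$ lies in $S$. So Lemma~\ref{mackey} exhibits $\R_\gamma\I_\nu\FM\CC$ as an extension of objects of $\mathcal I$. Thus $\rho$ occurs in $H^{\mathrm{even}}\KC'_x$ for some $\KC'\in\mathcal I$, and Step 2 applies.

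Suppose now that $M=L$. Put $\GC=\I_\gamma\KC\in D(S_0)$. By \eqref{trans}, $\GC=\I_\nu\FC$ with $\nu=n\gamma+\lambda$, and $D(S_0\nu)=D(S\lambda)$. By $(*)$ and induction, $\End^\bullet(\GC)$ has depth at least $\dim S\lambda=\dim Z(L)+2$. Lemma~\ref{nocusp} gives $\Hom^\bullet(\GC,\FM\CC)=0$. Since $\CC$ is clean, this space may be computed on the orbit $Lx$, that is, in $D_C(\pt)$. By Lemma~\ref{point}, $\rho$ does not occur in $H^\bullet\GC_x$ at all. Finally $\GC_x\approx\KC_x$ by Lemma~\ref{local}(2).
\end{proof}

\begin{proof}[Proof of (b)]
Let $\CC$ be the reduction of a cuspidal complex. Let $\mu$ be a cocharacter of $\GB$ and $x\in\NC^\mu$. Choose a maximal torus $S$ of $\GB_x$ containing $\mu$. Apply Lemma~\ref{local}(1) to $\R_\mu\CC$ and a generic cocharacter in the relevant cone. With \eqref{trans}, this gives a cocharacter $\nu$ of $S$ such that $D(\nu)=D(S)$ and $(\R_\mu\CC)_x\approx(\R_\nu\CC)_x$.

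If $x$ is distinguished, then $\nu$ is a multiple of $\gamma$ modulo $Z(G)$. So $(\R_\nu\CC)_x$ is an even shift of the stalk or costalk of $\CC$ at $x$. It is even by Theorem~\ref{clean}.

If $x$ is not distinguished, we show that $\R_\nu\CC=0$. By Braden's theorem we may replace $(\nu,\CC)$ by $(-\nu,\DM\CC)$, and so assume that $\nu$ is admissible. Here $\dim S>\dim Z(G)+1$, and $D(S)$ is attached to a proper Levi subgroup. By (c) for that subgroup, $D(S)$ is generated by strongly even complexes $\FC$. For such $\FC$, the module $\End^\bullet(\I_\nu\FC)$ has depth at least $\dim S$, by (a) and $(*)$. Lemma~\ref{nocusp} now gives
\[
\Hom^\bullet(\R_\nu\CC,\FC)=\Hom^\bullet(\CC,\I_\nu\FC)=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of (c)]
We work over $\OM$. Let $\KC_0$ be the sum of the complexes $\Ind_M^G\CC$ over all series. It is strongly even by (a) and (b). By (L1), its stalk at any $x\in\NC$ contains every indecomposable $\OM A_G(x)$-lattice as a summand.

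Given $x\in\NC^S$, choose a Jacobson--Morozov cocharacter $\gamma$ of $x$ commuting with $S$. Choose a generic cocharacter $\nu$ of $S\gamma$ with negative weights on $V/[\fg,x]$, so that $D(\nu)=D(S\gamma)$. Then
\[
\KC=\I_\gamma\R_\nu\KC_0\in D(S)
\]
is strongly even. By Lemma~\ref{local}, it is supported on the closure of the orbit of $x$, and $\KC_x\approx(\KC_0)_x$ as representations of the subgroup $\pi_0(\GB_x^S)$ of $A_G(x)$. Every indecomposable lattice for this subgroup is thus a summand of $H^\bullet\KC_x$. By \cite[Theorem 2.12]{JMW}, the required extensions are even shifts of summands of $\KC$.
\end{proof}

Take $S$ trivial and forget the action of $\CM^\times$. We see that every $\EC(\OC,\LC)$ exists over $\OM$, and is a summand of the image of a strongly even complex. The same holds for Levi subgroups. By uniqueness of parity sheaves and (a), the functors $\Ind$ and $\Res$ preserve even complexes. So does $\Res'$, by duality.

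\section{Perversity and characters}\label{sec-perv}

\subsection{Perversity}

\begin{prop}\label{perv}
Every parity sheaf $\EC=\EC(\OC,\LC)$ over $\OM$ is a summand of $\Ind_L^G\FC$, where $\FC=\ic(\OC_L,\LC_L)$ is clean and $\OC_L$ contains the cuspidal orbit of the series of $(\OC_L,\LC_L)$. In particular $\EC$ is perverse, and all simple summands of $\KM\EC$ lie in one series.
\end{prop}

\begin{proof}
We use induction on the semi-simple rank. Let $M$ be the Levi subgroup of the series of $(\OC,\LC)$.

Suppose that $\fm\not\supset\fg''$, and choose $P$ as in Lemma~\ref{marks}. By (L4) and uniqueness, $\KM\ic(\OC,\LC)$ is a summand of $\KM\EC$. Clearing denominators gives a map $\EC\to\ic(\OC,\LC)$ which is non-zero on $\OC$. By naturality, $\theta_P$ acts on $\EC|_\OC$ by the unit $|(G/P)^M|$. As $\End(\EC)$ is local, $\theta_P$ is an automorphism of $\EC$. So $\EC$ is a summand of $\Ind\Res\EC$. Since $\Res\EC$ is even, $\EC$ is a summand of $\Ind\EC'[n]$ for a parity sheaf $\EC'$ of a proper Levi subgroup. By induction $\Ind\EC'$ is perverse, and restriction to $\OC$ shows that $n=0$. We conclude by induction and transitivity.

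Suppose that $\fm\supset\fg''$. On the simply connected cover, the pair is an external product of a cuspidal pair on $\fg''$ and pairs for groups $SL_n$. Consider one of the latter, with central character $\chi$ of order $d$; note that $p\nmid d$. By (L3) its Jordan type is $(d\tau_1,d\tau_2,\dots)$ for a partition $\tau$ of $n/d$. Let $\tau'$ be the transposed partition, and take the Levi subgroup with blocks $d\tau'_1,d\tau'_2,\dots$. In it take the orbit all of whose Jordan blocks have size $d$, with its rank one local system of central character $\chi$. Every orbit in the boundary has a Jordan block of size less than $d$, and so carries no non-zero local system with central character $\chi$. Hence our local system is clean. The induced orbit has Jordan type $(d\tau_1,d\tau_2,\dots)$.

Take the product of these data over all factors $SL_n$, together with the cuspidal pair on $\fg''$, which is clean by Theorem~\ref{clean}. The central character is that of $\LC$, so the product descends to a Levi subgroup $L$ of $G$. We obtain a clean, and hence even, complex $\FC$ of the required form. Then $\Ind_L^G\FC$ is even, with support $\ov\OC$. By (L3), its restriction to $\OC$ is a non-zero sum of copies of $\LC[\dim\OC]$. It therefore has $\EC$ as a summand.
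\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)--(3)]
Let $x\in\OC$, and take the sum of parity sheaves which extends the regular representation $\OM A_G(x)$. Restrict its scalars to $\ZM_p$, and then extend them along $\ZM_p\to k$. Its stalks and costalks are free, so the result is again even and perverse. Its restriction to $\OC$ is a multiple of $kA_G(x)$, of which each indecomposable $\LC$ is a summand. This gives (1) and (2). Both changes of scalars commute with induction and restriction, which gives (3).
\end{proof}

\subsection{Young modules}

Fix a series $(M,\CC)$, with $\CC$ supported on $\ov{\OC_M}$, and put $W_M=N_G(M)/M$. This is a Coxeter group. Its parabolic subgroups are the groups $W_M^L=N_L(M)/M$ for Levi subgroups $L\supset M$. A \emph{Young module} is an indecomposable summand of one of the permutation modules $\OM[W_M^L\backslash W_M]$. Put $\SC_L=\Ind_M^L\CC$ and $\SC=\SC_G$.

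We recall the generalised Springer correspondence in its Fourier form; see \cite[\S\S 3, 4, 9]{Lu1}, \cite[\S 2]{AHJR1} and \cite[\S\S 3, 4]{AHJR2}. Put $\fz^\circ=\fz(\fm)\cap\fm^\circ$. The map
\[
f:G\times^M(\fz^\circ+\OC_M)\to Y=G\cdot(\fz^\circ+\OC_M)
\]
is a Galois covering with group $W_M$. The cuspidal local system gives a local system $\wt\LC$ on the source, irreducible over $\KM$ and over $\FM$. Over either field, $\widehat\SC$ is the intersection cohomology extension of $f_*\wt\LC$. Over $\KM$ we have
\[
\End(\KM\SC)=\bigoplus_{w\in W_M}\Hom(w^*\KM\wt\LC,\KM\wt\LC)\cong\KM W_M,
\]
where $w$ spans the summand indexed by $w$. This labels the simple complexes of the series by the irreducible characters of $W_M$; we write them $\ic_\psi$. Exactly one pair of the series lies on $G\cdot\OC_M$, and none lies on a smaller orbit in its closure. We normalise the isomorphism so that this pair corresponds to the trivial character. The map $\End(\KM\SC_L)\to\End(\KM\SC)$ given by induction is then the inclusion of group algebras.

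\begin{thm}\label{young}
We have $\End(\SC)=\OM W_M$. The functor $\VM=\Hom(\SC,-)$ gives a bijection from the parity sheaves $\EC(\OC,\LC)$ with $(\OC,\LC)$ in the series of $(M,\CC)$ to the Young modules of $W_M$. Moreover
\[
\KM\EC\cong\bigoplus_\psi\ic_\psi^{\oplus[\KM\VM\EC:\psi]}.
\]
\end{thm}

The stalks of $\EC$ are free. The formula therefore gives the graded dimensions of the stalks of $\FM\EC$ in terms of those of the $\ic_\psi$.

\begin{proof}
By cleanness and base change, $\widehat\SC|_Y$ is a shift of $f_*\wt\LC$ over $\OM$ as well. As $\FM\wt\LC$ is irreducible, each $w\in W_M$ is a scalar multiple of an isomorphism $w^*\wt\LC\to\wt\LC$ over $\OM$. The scalar is a unit because $w$ has finite order. So $\End(f_*\wt\LC)=\OM W_M$. Restriction to $Y$ is a map $\End(\SC)\to\OM W_M$ between free modules of equal rank. It is injective modulo $\varpi$, since $\FM\widehat\SC$ is an intersection cohomology complex. Hence it is an isomorphism.

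By Theorem~\ref{clean}, the perverse sheaves $\CC\otimes U$, for finitely generated $\OM$-modules $U$, form a direct factor of the category of equivariant perverse sheaves for $M$. So $\CC$ is projective. As $\Res'$ is exact, $\SC$ is projective and $\VM$ is exact.

For $L\supset M$, let $\FC_L$ be the parity sheaf of the pair of our series which lies on $L\cdot\OC_M$. By Proposition~\ref{perv} and minimality of this pair, $\KM\FC_L$ is simple. Since the stalks and costalks of $\FC_L$ are free, $\FM\FC_L$ is simple too. A generator of $\Hom(\SC_L,\FC_L)\cong\OM$ is non-zero modulo $\varpi$, and so is surjective by Nakayama's lemma. Inducing, we get a surjection
\[
\SC\to\PC_L=\Ind_L^G\FC_L .
\]
Over $\KM$ it is the projection given by the averaging idempotent of $W_M^L$.

As $\PC_L$ is torsion free, $\VM\PC_L$ is the image of $\OM W_M$ under this projection, namely $\OM[W_M^L\backslash W_M]$. If $\GC$ is a torsion free perverse sheaf, a map $\SC\to\GC$ factors through $\PC_L$ if and only if it does so over $\KM$. Thus
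\[
\Hom(\PC_L,\GC)=(\VM\GC)^{W_M^L}=\Hom_{W_M}(\VM\PC_L,\VM\GC).
\]
So $\VM$ is fully faithful on the $\PC_L$, and it matches their indecomposable summands with the Young modules. The $\PC_L$ are even and perverse, so these summands are parity sheaves of the series. All such parity sheaves occur, by Proposition~\ref{perv}. The formula follows since $\KM\EC$ is semi-simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(4)]
The condition says that all intersection cohomology complexes are even. It is unaffected by field extensions, so we may take $k=\FM$. By freeness of stalks and costalks, $\FM\EC$ is an intersection cohomology complex if and only if $\KM\EC$ is. This happens if and only if the character of $\VM\EC$ is irreducible. If $p\nmid|W|$, then $p\nmid|W_M|$, and every indecomposable $\OM W_M$-lattice has irreducible character. If $p$ divides $|W|$, the projective cover of the trivial $\OM W$-module is a Young module with reducible character.
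\end{proof}

\section{Arbitrary coefficients}\label{sec-any}

In this section we make no assumption on $p$, and prove Theorem~\ref{anyp}.

\subsection{Standard resolutions}

The Jacobson--Morozov resolutions are the case $\chi=h$, $n=2$ of the next result.

\begin{prop}
Let $\chi$ be a cocharacter of $G$, with parabolic subgroup $P$, and let $n>0$. Each fibre of $\pi:G\times^P\fg^{\chi\ge n}\to\NC$ has free integral cohomology, concentrated in even degrees.
\end{prop}

\begin{proof}
We have $\pi_*\underline\ZM\approx\I_\lambda\underline\ZM$ for $\lambda=(2\chi,n)$. Fix $x\in\NC$ and a Jacobson--Morozov cocharacter $\gamma=(h,1)$ of $x$. Put $G_0=Z_G(h)$ and $\fg_2=V^\gamma$. We may assume that $\chi$ and $h$ lie in one maximal torus $T$. By Lemma~\ref{local}(1), it suffices to study the stalk of $\R_\gamma\I_\lambda\underline\ZM$ at $x$. Restriction takes the constant sheaf on a vector space to an even shift of a constant sheaf. So, by Lemma~\ref{mackey}, it suffices to study the stalks at $x$ of the complexes $\I_{w\lambda}\underline\ZM$ on $\fg_2$.

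On $\fg_2$ and on $G_0$, the cocharacter $w\lambda$ acts in the same way as the cocharacter $\xi=2w\chi-nh$ of $G$. Let $Q\subset G_0$ be the parabolic subgroup defined by $\xi$. Up to an even shift, the stalk in question is the cohomology of
\[
Y=\{gQ\in G_0/Q \mid \Ad(g^{-1})x\in\fg_2^{\xi\ge0}\}.
\]
Let $B$ be the Borel subgroup of $G$ defined by $N^2\xi+Nh+\eta$, where $\eta$ is a regular cocharacter of $T$ and $N\gg0$. Then $\Lie B\cap\fg_2=\fg_2^{\xi\geq0}$ and $B_0=B\cap G_0\subset Q$. Hence the inverse image $\wt Y$ of $Y$ in $G_0/B_0$ is the intersection of the Springer fibre $\mathcal B_x$ with the component $G_0B/B$ of $(G/B)^h$. It is thus open and closed in $\mathcal B_x^h$.

By \cite[Theorem 3.9]{DLP}, if $s\in G$ is semi-simple and $\Ad(s)x\in\CM^\times x$, then the integral homology of $\mathcal B_x^s$ is free and vanishes in odd degrees. Take $s=h(t)$ with $t$ generic. It follows that the cohomology of $\wt Y$ is free and even. The map $H^\bullet(G_0/B_0,\ZM)\to H^\bullet(Q/B_0,\ZM)$ is surjective, so by the Leray--Hirsch theorem $H^\bullet(Y,\ZM)$ is a summand of $H^\bullet(\wt Y,\ZM)$.
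\end{proof}

The direct image of a constant sheaf under $\pi$ is therefore $*$-even, for any coefficients. It is self-dual up to an even shift, and hence even. This proves Theorem~\ref{anyp}(1).

\subsection{Bad primes}

\begin{proof}[Proof of Theorem~\ref{anyp}(2)]
Suppose that $p$ is good. Without changing $\NC$, we may replace $G$ by a product of general linear groups and simply connected simple groups not of type $A$. Then $p$ is pretty good, and Theorem~\ref{main} applies.

Suppose that $p$ is bad; we may assume that $\fg$ is simple. Let $X$ be the closure of a minimal nilpotent orbit $U$, of dimension $d$. Let $\EC$ be a perverse sheaf on $X$ such that $\underline k_U[d]$ is a summand of $\EC|_U$. The costalk of $\EC$ at $0$ lies in degrees $\geq0$, so $H^{m+d}(U,k)$ is a summand of $H^m(\EC_0)$ for $m\le-2$. Assume that the type of $U$ and the prime $p$ appear in the following table:
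\[
\begin{array}{c|c|c|c}
B_n,\ C_n,\ D_n,\ F_4& G_2&E_6,\ E_7&E_8\\ \hline
2&3&2,3&2,3,5
\end{array}
\]
By \cite[Proposition 4.22]{JMW} and its proof, $H^m(U,\ZM)$ has $p$-torsion for some $m\le d-2$. Then $H^\bullet(U,k)$ is non-zero in some odd degree $\leq d-2$, and $\EC$ is not even. Two bad cases are missing from the table.

Let $\fg$ be of type $F_4$ and $p=3$. The transverse slice to the orbit $\wt A_2$ in the closure of the orbit $\wt A_2+A_1$ is the minimal singularity of type $G_2$ \cite{FJLS}. Restriction to the slice preserves $*$-evenness, and preserves perversity up to an even shift. So the constant sheaf on $\wt A_2+A_1$ has no perverse even extension.

Let $\fg$ be of type $G_2$ and $p=2$, and let $\OC_8$, $\OC_6$ be the orbits of dimensions $8$ and $6$. The normalisation of $\ov{\OC_8}$ is bijective, and is the minimal orbit closure of type $B_3$ \cite{LS}. We use it to identify $U=\OC_8\cup\OC_6$ topologically with that minimal orbit. Let $\EC$ be a perverse extension of $\underline k_{\OC_8}[8]$, and let $i:\OC_6\to U$ be the inclusion. The complexes $i^*\underline k_U[8]$ and $i^!\underline k_U[8]$ lie in degrees $-8$ and $-4$. The complexes $i^*\EC$ and $i^!\EC$ lie in degrees $\le-6$ and $\geq-6$. So
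\[
\Hom^1(i^*\underline k_U[8],i^!\EC)=\Hom^1(i^*\EC,i^!\underline k_U[8])=0,
\]
and the identity on $\OC_8$ extends to maps $\underline k_U[8]\to\EC|_U\to\underline k_U[8]$. Their composition is the identity. The case of $B_3$ in the table now shows that $\EC$ is not even.
\end{proof}

\end{document}
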